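\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal A}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\title{Large negative values in the Dirichlet divisor problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Delta(x)$ be the error term in the Dirichlet divisor problem. We prove that
\[
\liminf_{x\to\infty}\frac{\Delta(x)}{(x\log x)^{1/4}}=-\infty,
\]
with an additional power of $\log\log x$. Hardy proved the corresponding statement for positive values in 1916. For negative values the best previous result, due to Corr\'adi and K\'atai in 1967, had size $x^{1/4}(\log x)^{o(1)}$. The exponent $1/4$ of $\log x$ is conjecturally best possible. We prove the same result for the error term in the mean square of $\zeta(\frac12+it)$, and its analogue for the three-dimensional divisor problem.
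\end{abstract}

\maketitle

\section{Introduction}

Let $d_k(n)$ be the $k$-fold divisor function, and put
\[
\Delta_k(x)=\sum_{n\le x}d_k(n)-\operatorname*{Res}_{s=1}\frac{\zeta(s)^kx^s}{s},\qquad
E(T)=\int_0^T|\zeta(\tfrac12+it)|^2dt-T\Big(\log\frac T{2\pi}+2\gamma-1\Big).
\]
We write $\Delta=\Delta_2$ and $d=d_2$, and $\log_j$ denotes the $j$-fold iterated logarithm. The notation $f=\Omega_+(g)$ means $\limsup f/g>0$, and $f=\Omega_-(g)$ means $\liminf f/g<0$. If both hold we write $f=\Omega_\pm(g)$.

\subsection{Previous results}
Hardy \cite{Har} proved that
\[
\Delta(x)=\Omega_+\big((x\log x)^{1/4}\log_2x\big),\qquad \Delta(x)=\Omega_-(x^{1/4}).
\]
Hafner \cite{Haf1} improved the first estimate. Soundararajan \cite{So} found still larger values of $|\Delta|$, without control of the sign, and his bound was refined by Sourmelidis and by Mahatab (see \cite{Ma,La}). Recently Lamzouri \cite{La} proved
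\begin{equation}\label{eq:La}
\Delta(x)=\Omega_+\big((x\log x)^{1/4}(\log_2x)^{\frac34(2^{4/3}-1)}\big).
\end{equation}
This is conjectured to be the maximal order of $|\Delta(x)|$; see \cite{So,La}.

Much less has been known about negative values. Following Gangadharan \cite{Ga}, Corr\'adi and K\'atai \cite{CK} showed in 1967 that, for some $c>0$,
\begin{equation}\label{eq:CK}
\Delta(x)=\Omega_-\Big(x^{1/4}\exp\big(c(\log_2x)^{1/4}(\log_3x)^{-3/4}\big)\Big).
\end{equation}
This has remained the record (see \cite[\S1]{La}). Its gain over $x^{1/4}$ is smaller than every positive power of $\log x$. The best $\Omega_-$ result for $E(T)$, due to Hafner and Ivi\'c \cite{HI}, is the exact analogue of \eqref{eq:CK}.

For general $k$, Szeg\H o and Walfisz \cite{SW} found values of $\Delta_k(x)$ of size $(x\log x)^{(k-1)/(2k)}(\log_2x)^{k-1}$. They obtained both signs for $k\ge4$, but only the positive sign for $k=2,3$. The later improvements \cite{Haf2,So,KM} also give no negative values when $k=2,3$.

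\subsection{New results}
For $k\in\{2,3\}$ let $\rho_k$ be the unique solution in $(0,1)$ of
\begin{equation}\label{eq:rho}
\rho+\rho\log(k/\rho)=k-1,
\end{equation}
and put
\[
\theta_k=\frac{k-1}{2k},\qquad \alpha_k=\rho_k\log k-k+2,\qquad \beta_k=k-2+\theta_k\alpha_k.
\]
By \eqref{eq:rho}, $\alpha_k=1-\rho_k+\rho_k\log\rho_k>0$. Numerically,
\[
\rho_2=0.3733\ldots,\quad\beta_2=0.0646\ldots,\qquad \rho_3=0.9137\ldots,\quad\beta_3=1.0012\ldots.
\]

\begin{thm}\label{thm:main}
For every sufficiently large $Z$, each of the following inequalities has a solution $x\in[Z,Z^{21}]$:
\begin{align*}
\Delta(x)&\le-(x\log x)^{1/4}(\log_2x)^{\beta_2}(\log_3x)^{-4},\\
E(x)&\le-(x\log x)^{1/4}(\log_2x)^{\beta_2}(\log_3x)^{-4},\\
\Delta_3(x)&\le-(x\log x)^{1/3}(\log_2x)^{\beta_3}(\log_3x)^{-4}.
\end{align*}
\end{thm}

Together with the results of \cite{SW} and the $\Omega_+$ theorem of \cite{HI}, this gives the following.

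\begin{cor}
We have $\Delta_k(x)=\Omega_\pm\big((x\log x)^{(k-1)/(2k)}\big)$ for every $k\ge2$, and $E(T)=\Omega_\pm\big((T\log T)^{1/4}\big)$.
\end{cor}

Thus both signs of $\Delta$ attain the conjectured power of $\log x$. We do not claim that the exponents $\beta_k$ are optimal, and $\beta_2$ is smaller than the exponent in \eqref{eq:La}. The method does not give the analogous $\Omega_+$ result in the circle problem, because Lemma \ref{lem:dip} needs a pole of order at least two.

\subsection{The method}
Vorono\"i's formula reduces the study of $\Delta$ to that of a smoothed form of
\[
F(t)=\sum_n d(n)n^{-3/4}\cos(t\sqrt n-\pi/4).
\]
The proof of \eqref{eq:CK} prescribes the phases $t\sqrt n$ individually, and quantitative forms of Kronecker's theorem are too weak to handle many of them. We use instead the approach to large zeta sums of Dong, Wang and Zhang \cite{DWZ}. It has three ingredients.
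\begin{itemize}
\item Phases are aligned by a long resonator, using positivity in place of Diophantine information (\cite[\S5]{DWZ}, following \cite{AMM} and Munsch).
\item Nearly equal frequencies of the resonator are grouped together (\cite[\S7]{DWZ}, following \cite{Ai,BS}).
\item A small twist of the aligned phases changes the direction of the sum (\cite[\S4]{DWZ}, following Granville and Soundararajan).
\end{itemize}
Moving slightly away from an aligned point is also the classical way to obtain both signs of $\Delta_k$ for $k\ge4$. Resonance has been applied to $\Delta$ before \cite{Ma,La}, but not to find negative values.

We add two things. First, for $k=2,3$ the leading term vanishes just to the left of an aligned point, and \emph{the next term is negative} (Lemma \ref{lem:dip}). It is smaller than the peak by only one logarithm of the length of the sum. To detect it, nearly all of the sum must be aligned very accurately.

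Second, at height $X$ one can ordinarily align only about $\log X$ frequencies, and we pass this limit by a dichotomy. If the important frequencies contain a large subset without approximate additive relations, a Riesz product gives a negative value directly (\S\ref{sec:I}). If they do not, the frequencies of the resonator fall into few clusters, and all the important frequencies can be aligned at once (\S\ref{sec:II}). The use of Riesz products on such subsets is borrowed from the theory of Sidon sets (Drury, Pisier, Bourgain).

\section{Reduction to a trigonometric series}

Fix $k\in\{2,3\}$ and drop the subscripts from $\rho,\theta,\alpha,\beta$. We take either $\eps_n=1$ for all $n$, or $k=2$ and $\eps_n=(-1)^n$. Put
\[
\lambda_n=n^{1/k},\qquad a_n=d_k(n)n^{\theta-1},\qquad \varphi=\frac{(k-3)\pi}4,
\]
\[
F_Y(t)=\sum_{n\ge1}\eps_na_ne^{-(n/Y)^{2/k}}\cos(\lambda_nt+\varphi).
\]
Throughout, $X$ is large, implied constants are absolute, and $c_0,c_1,\dots$ are positive constants. We set
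\[
L=\log_2X,\quad \ell=\log_3X,\quad h=\Big\lfloor\frac{\log X}{\ell^2}\Big\rfloor,\quad N=\lceil hL^\alpha\rceil,\quad M=\frac N{\ell^2},\quad B=N^\theta L^{k-2}.
\]
Then $\log M\sim\log N\sim L$, and
\begin{equation}\label{eq:B}
B\ell^{-3}\gg(\log X)^\theta L^\beta\ell^{-11/3}.
\end{equation}
Since $\sum_{n\le y}d_k(n)\ll y(\log2y)^{k-1}$, partial summation gives, for $Y\ge1$,
\begin{equation}\label{eq:mass}
\sum_{n\le Y}a_n\ll\sum_{n\ge1}a_ne^{-\frac12(n/Y)^{2/k}}\ll Y^\theta(\log2Y)^{k-1}.
\end{equation}
For $Y\le N$ the right side is $O(BL)$.

\begin{prop}\label{prop}
For every large $X$ there are $Y\in\{M,N\}$ and $t\in[\frac12X^{1/4},2X^2]$ such that $F_Y(t)\le-c_0B\ell^{-3}$.
\end{prop}

We prove this in \S\S\ref{sec:prep}--\ref{sec:II}.

\begin{proof}[Deduction of Theorem \ref{thm:main}]
Let $X=Z^3$, and take $Y,t$ from the proposition.

\emph{The functions $\Delta_2$ and $\Delta_3$.} Here $\eps_n=1$. Proposition 4 of Soundararajan \cite{So} states that, for $y,H\ge2$ and any fixed $\delta>0$,
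\begin{multline*}
\frac{H^{1/k}}{\sqrt\pi}\int_\R\Delta_k(y^ke^{v/y})e^{-v^2H^{2/k}}dv\\
=\frac{y^{(k-1)/2}}{\pi\sqrt k}\sum_{n\ge1}a_ne^{-\pi^2(n/H)^{2/k}}\cos(2\pi k\lambda_ny+\varphi)+O_\delta\big(y^{k/2-3/5}H^{1/2+\delta}\big).
\end{multline*}
Take $H=\pi^kY$ and $y=t/(2\pi k)$. As $Y\le(\log X)^2$, the right side equals
\[
\frac{y^{(k-1)/2}}{\pi\sqrt k}\big(F_Y(t)+o(1)\big).
\]
The left side is an average against a probability density. The range $|v|>y$ contributes $O(1)$ to it, because $\Delta_k(x)\ll1+x^2$ for $x>0$. Hence $\Delta_k(x)\le-c_1x^\theta B\ell^{-3}$ for some $x\asymp t^k$. This $x$ lies in $[X^{1/3},X^7]=[Z,Z^{21}]$, and \eqref{eq:B} gives the claim.

\emph{The function $E$.} Here $k=2$ and $\eps_n=(-1)^n$. Let $G(T)=\int_0^T(E(y)-\pi)\,dy$. The formula of Hafner and Ivi\'c \cite{HI} (see also \cite[Chapter 3]{Iv}) gives
\[
G(T)=\frac12\Big(\frac{2T}\pi\Big)^{3/4}f(\sqrt{8\pi T})+O(T^{2/3}\log T),\qquad
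f(\tau)=\sum_{n\ge1}\frac{(-1)^nd(n)}{n^{5/4}}\sin\Big(\tau\sqrt n-\frac\pi4\Big).
\]
The function $f$ is bounded. So $g(\tau)=\tau^{-3/2}G(\tau^2/8\pi)$ satisfies
\[
g(\tau)=c_2f(\tau)+O(\tau^{-1/7}),\qquad g'(\tau)=\frac{E(\tau^2/8\pi)}{4\pi\tau^{1/2}}+O(\tau^{-1/2}).
\]
Let $\psi(v)=(Y/4\pi)^{1/2}e^{-Yv^2/4}$, so that $\int_\R\psi(v)e^{i\xi v}dv=e^{-\xi^2/Y}$. Integration by parts gives
\[
\int_{-1}^1g'(t+v)\psi(v)\,dv=-c_2\int_\R f(t+v)\psi'(v)\,dv+O(1+t^{-1/7}Y^{1/2})=c_2F_Y(t)+O(1),
\]
where the last step is a termwise integration. Hence $E(x)\le-c_3x^{1/4}B\ell^{-3}$ for some $x\asymp t^2$, and we conclude as before.
\end{proof}

\section{Two lemmas}\label{sec:prep}

The first lemma finds a large negative value of $F_M$ just to the left of the origin.

\begin{lem}\label{lem:dip}
Let $U=4\sqrt\ell$ and $u=UM^{-1/k}$. Then $F_M(-u)\le-c_4B\ell^{-7/6}$.
\end{lem}

\begin{proof}
There is a real polynomial $Q$ of degree $k-1$, with positive leading coefficient, such that
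\begin{equation}\label{eq:sum}
\sum_{n\le y}\eps_nd_k(n)=\int_0^yQ(\log v)\,dv+O(y^{3/4})\qquad(y\ge1).
\end{equation}
For $\eps_n=1$ this follows from the hyperbola method. For $\eps_n=(-1)^n$, write $D(y)=\sum_{n\le y}d(n)$. The identity $\sum(-1)^nd(n)n^{-s}=\zeta(s)^2\big(1-2(1-2^{-s})^2\big)$ shows that the left side of \eqref{eq:sum} is $-D(y)+4D(y/2)-2D(y/4)$. So \eqref{eq:sum} holds with leading coefficient $1/2$.

We have $F_M(-u)=\sum_n\eps_nd_k(n)b(n)$, where
\[
b(y)=y^{\theta-1}e^{-(y/M)^{2/k}}\cos\big(U(y/M)^{1/k}-\varphi\big),\qquad b'(y)\ll Uy^{\theta-2}e^{-\frac12(y/M)^{2/k}}.
\]
Partial summation and the substitution $y=Mv^k$ give
\begin{equation}\label{eq:FI}
F_M(-u)=\int_0^\infty Q(\log y)b(y)\,dy+O(UM^{\theta-1/5})=kM^\theta I+O(UM^{\theta-1/5}),
\end{equation}
where, with $\sigma=(k-1)/2$ and $P(z)=Q(\log M+kz)$,
\[
I=\Re\Big(e^{-i\varphi}\int_0^\infty P(\log v)\,v^{\sigma-1}e^{-v^2+iUv}\,dv\Big).
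\]

Move the path of integration to the segment from $0$ to $iU/2$, followed by the ray $iU/2+[0,\infty)$. This is allowed because $\sigma>0$ and the integrand decays rapidly in the half-strip between the paths. On the ray $v=r+iU/2$ we have $-v^2+iUv=-r^2-U^2/4$. The ray therefore contributes $O(L^2e^{-U^2/4})=O(L^{-2})$.

On the segment put $v=iy$. The resulting phase factor is
\[
e^{i(\pi\sigma/2-\varphi)}=i.
\]
Since $P$ is real and has degree at most $2$, we have $\Re\big(iP(z+i\pi/2)\big)=-\frac\pi2P'(z)$ for real $z$. Therefore
\[
I=-\frac\pi2\int_0^{U/2}P'(\log y)\,y^{\sigma-1}e^{y^2-Uy}\,dy+O(L^{-2}).
\]
In this range $e^{-Uy}\le e^{y^2-Uy}\le e^{-Uy/2}$, so
\[
\int_0^{U/2}y^{\sigma-1}e^{y^2-Uy}dy\asymp U^{-\sigma},\qquad
\int_0^{U/2}|\log y|\,y^{\sigma-1}e^{y^2-Uy}dy\ll U^{-\sigma}\log U.
\]
If $k=2$, then $P'$ is a positive constant. If $k=3$, then $P'(\log y)=c_5\log M+O(1+|\log y|)$. In both cases $-I\gg L^{k-2}U^{-\sigma}\gg L^{k-2}\ell^{-1/2}$. Since $M^\theta\ge N^\theta\ell^{-2/3}$, the lemma follows from \eqref{eq:FI}.
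\end{proof}

Write each $n$ uniquely as $n=q^km$ with $m=m(n)$ free of $k$-th powers. Then $\lambda_n=q\lambda_m$. Let $\omega(m)$ be the number of distinct prime factors of $m$, and put
\[
j_0=\rho\ell-2\log\ell,\qquad \A=\{m\le N:\ m\text{ is $k$-free},\ \omega(m)>j_0\}.
\]
The second lemma says that each element of $\A$ has a large coefficient, and that the terms not coming from $\A$ are negligible.

\begin{lem}\label{lem:A}
Every $m\in\A$ satisfies $a_m\gg B\ell^{-3}/h$. Moreover,
\begin{equation}\label{eq:rest}
\sum_{\substack{n\le N\\ m(n)\notin\A}}a_n+\sum_{n>N}a_ne^{-(n/M)^{2/k}}\ll B\ell^{-2}.
\end{equation}
\end{lem}

\begin{proof}
For $m\in\A$ we have
\[
d_k(m)\ge k^{j_0}=L^{\rho\log k}\ell^{-2\log k}\ge L^{\alpha+k-2}\ell^{-3}.
\]
The first claim follows, since $m^{\theta-1}\ge N^{\theta-1}$ and $N\asymp hL^\alpha$.

The function $r(n)=d_k(n)(\rho/k)^{\omega(m(n))}$ is multiplicative, with $0\le r\le d_k$ and $r(p)=\rho$. The standard upper bound for such functions \cite{Sh} gives
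\[
\sum_{n\le y}r(n)\ll\frac y{\log y}\exp\Big(\sum_{p\le y}\frac{r(p)}p\Big)\ll y(\log y)^{\rho-1}\qquad(y\ge2).
\]
So the first sum in \eqref{eq:rest} is at most
\[
(k/\rho)^{j_0}\sum_{n\le N}r(n)n^{\theta-1}\ll N^\theta L^{\rho-1+\rho\log(k/\rho)}\ell^{-2\log(k/\rho)}\le B\ell^{-2},
\]
by \eqref{eq:rho} and the inequality $k/\rho>e$. Finally $(N/M)^{2/k}\ge\ell^{4/3}$, so by \eqref{eq:mass} the second sum is $\ll BL\exp(-\frac12\ell^{4/3})\ll B/L$.
\end{proof}

For an integer vector $v=(v_m)$ write $v\cdot\lambda=\sum v_m\lambda_m$ and $|v|=\sum|v_m|$. Call a set $S\subseteq\A$ \emph{independent} if
\[
|e\cdot\lambda|>1/X\qquad\text{for every nonzero }e\in\{-1,0,1\}^S.
\]
We prove Proposition \ref{prop} in two cases, according to whether $\A$ has an independent subset of size $h$.

\section{First case: a Riesz product}\label{sec:I}

Suppose that $S\subseteq\A$ is independent and $|S|=h$. We use the Fej\'er kernel
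\[
w(t)=\frac1{2\pi X}\Big(\frac{\sin(t/2X)}{t/2X}\Big)^2,\qquad W(\xi)=\int_\R w(t)e^{i\xi t}dt=\max(0,1-X|\xi|).
\]
In this section $v$ runs over $\{-1,0,1\}^S$. Consider the nonnegative functions
\begin{align*}
\Pi_0(t)&=\prod_{m\in S}(1+\cos\lambda_mt)=\sum_v2^{-|v|}e^{i(v\cdot\lambda)t},\\
\Pi(t)&=\prod_{m\in S}\Big(1-\frac{\eps_m}2\cos(\lambda_mt+\varphi)\Big)=\sum_vp(v)e^{i(v\cdot\lambda)t}.
\end{align*}
Here $p(0)=1$ and $|p(v)|=4^{-|v|}$. By independence $W(v\cdot\lambda)=0$ for $v\ne0$. Hence both $\Pi_0(t)w(t)\,dt$ and
\[
d\nu(t)=\Pi(t)w(t-X^2)\,dt
\]
are probability measures. In particular, for every real $\xi$,
\begin{equation}\label{eq:major}
\sum_v2^{-|v|}W(\xi+v\cdot\lambda)=\int_\R e^{i\xi t}\Pi_0(t)w(t)\,dt\le1.
\end{equation}

Let $J=\lfloor L/2\rfloor$. We claim that
\begin{equation}\label{eq:coef}
\int e^{i(\lambda_nt+\varphi)}d\nu(t)=-\frac{\eps_n}4\mathbf 1_S(n)+O(2^{-J})\qquad(1\le n\le N^2).
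\end{equation}
The left side equals
\[
e^{i\varphi}\sum_vp(v)e^{i(\lambda_n+v\cdot\lambda)X^2}W(\lambda_n+v\cdot\lambda).
\]
Since $W\ge0$, \eqref{eq:major} shows that the terms with $|v|>J$ contribute at most $2^{-J}$ in absolute value.

Now let $|v|\le J$. The number $\xi=\lambda_n+v\cdot\lambda$ is an algebraic integer of degree at most $3^{J+1}$. Its conjugates have modulus at most $N+J\sqrt N\le2N$. If $\xi\ne0$, its norm is a nonzero integer, and so
\[
|\xi|\ge(2N)^{-3^{J+1}}>1/X,
\]
because $3^{J+1}\log2N\ll Le^{0.55L}=o(\log X)$. Thus $W(\xi)=0$ unless $\xi=0$.

The $k$-th roots of distinct $k$-free positive integers are linearly independent over $\mathbb Q$ \cite{Be}. Hence $\xi=0$ exactly when $n\in S$, $v_n=-1$, and all other entries of $v$ vanish. For this vector $p(v)=-\frac14\eps_ne^{-i\varphi}$. This proves \eqref{eq:coef}.

The terms $n>N^2$ contribute $O(1)$ to $F_N$. By \eqref{eq:coef}, \eqref{eq:mass} and Lemma \ref{lem:A},
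\[
\int F_N\,d\nu=-\frac14\sum_{m\in S}a_me^{-(m/N)^{2/k}}+O(2^{-J}BL+1)\le-c_6B\ell^{-3}.
\]
Since $\Pi\le2^h=X^{o(1)}$ and $w(t)\ll X/t^2$, the set $|t-X^2|>X^2/2$ has $\nu$-measure $O(X^{-1/2})$. Also $F_N\ll BL$ everywhere, so this set contributes $o(1)$ to the integral. Therefore $F_N(t)\le-\frac12c_6B\ell^{-3}$ for some $t\in[\frac12X^2,\frac32X^2]$. This proves Proposition \ref{prop} in the first case.

\section{Second case: a long resonator}\label{sec:II}

Suppose now that no subset of $\A$ of size $h$ is independent. This includes the possibility $|\A|<h$. Let
\[
K=\lceil L^8\rceil,\qquad\mathcal V=\{0,1,\dots,K-1\}^\A,\qquad
R(t)=\prod_{m\in\A}\sum_{j=0}^{K-1}e^{ij\lambda_mt}=\sum_{v\in\mathcal V}e^{i(v\cdot\lambda)t}.
\]
The number of terms of $R$ may exceed every fixed power of $X$. However, its frequencies lie in few clusters.

\begin{lem}\label{lem:cluster}
There is a set $\mathcal Z\subset\R$ with $|\mathcal Z|\le X^{o(1)}$ such that, for every $v\in\mathcal V$, the number $v\cdot\lambda$ is within $KN^2/X$ of a point of $\mathcal Z$.
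\end{lem}

\begin{proof}
Let $v\in\mathbb Z_{\ge0}^\A$ satisfy $|v|\le KN$, and suppose that its support has at least $h$ elements. By hypothesis there is a nonzero vector $e$ with entries in $\{-1,0,1\}$, supported inside the support of $v$, with $|e\cdot\lambda|\le1/X$. Replacing $e$ by $-e$ if necessary, we may assume $\sum e_m\ge0$. Then some entry of $e$ equals $1$. Put
\[
j=\min\{v_m:e_m=1\},\qquad v'=v-je.
\]
The vector $v'$ is nonnegative, it satisfies $|v'|\le|v|$, and its support is strictly smaller than that of $v$. Also $|v\cdot\lambda-v'\cdot\lambda|\le KN/X$.

Start from any $v\in\mathcal V$ and repeat this step. After at most $N$ steps we reach a nonnegative vector $v^*$ with fewer than $h$ nonzero entries, such that
\[
|v^*|\le KN,\qquad|v\cdot\lambda-v^*\cdot\lambda|\le KN^2/X.
\]
Since $KN/h=L^{O(1)}$, the number of possible vectors $v^*$ is at most
\[
\binom Nh\binom{KN+h}h\le\exp(O(h\ell))=X^{o(1)}.
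\]
Let $\mathcal Z$ be the set of the numbers $v^*\cdot\lambda$.
\end{proof}

Define the even probability measure
\[
d\mu(t)=\frac1{I_1}|R(t)|^2e^{-t^2/(2X)}dt,\qquad I_1=\int_\R|R(t)|^2e^{-t^2/(2X)}dt.
\]
The Fourier transform of $e^{-t^2/(2X)}$ is the positive function $\sqrt{2\pi X}\,e^{-X\xi^2/2}$.

\subsection*{Step 1: $\mu$ is concentrated on large $t$}
Partition $\mathcal V$ into classes $\mathcal V_z$, $z\in\mathcal Z$, using Lemma \ref{lem:cluster}. If $v,v'$ lie in the same class, then $|(v-v')\cdot\lambda|\le2KN^2/X\le X^{-1/2}$. Keeping only these pairs and applying Cauchy's inequality, we get
\[
I_1=\sqrt{2\pi X}\sum_{v,v'\in\mathcal V}e^{-X((v-v')\cdot\lambda)^2/2}\ge\sqrt X\sum_z|\mathcal V_z|^2\ge\frac{\sqrt X\,|\mathcal V|^2}{|\mathcal Z|}.
\]
Since $|R(t)|\le|\mathcal V|$, the density of $\mu$ is at most $X^{-1/2+o(1)}e^{-t^2/(2X)}$. Hence
\begin{equation}\label{eq:large}
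\mu\big(\{t:X^{1/4}\le|t|\le X\}\big)=1-o(1).
\end{equation}

\subsection*{Step 2: $\mu$ aligns the phases}
Put $\kappa(j)=\max(0,K-|j|)$. Then
\[
|R(t)|^2=\sum_{v\in\mathbb Z^\A}\Big(\prod_{m\in\A}\kappa(v_m)\Big)e^{i(v\cdot\lambda)t},
\]
and for every integer $j$,
\[
\tfrac12\big(\kappa(j-1)+\kappa(j+1)\big)\ge(1-1/K)\,\kappa(j).
\]
So for $m\in\A$, the function $\big(\cos\lambda_mt-(1-1/K)\big)|R(t)|^2$ is a finite sum of exponentials with nonnegative coefficients. Its integral against the Gaussian is therefore nonnegative, which means that
\begin{equation}\label{eq:align}
\int|e^{i\lambda_mt}-1|^2d\mu(t)\le\frac2K\qquad(m\in\A).
\end{equation}

For $n=q^km$ with $m\in\A$ we have
\[
|e^{i\lambda_nt}-1|\le\min\big(2,\,q|e^{i\lambda_mt}-1|\big)\le\big(2q|e^{i\lambda_mt}-1|\big)^{1/2}.
\]
By \eqref{eq:align} and H\"older's inequality, the $\mu$-integral of this is $\ll q^{1/2}K^{-1/4}\le q^{1/2}L^{-2}$. Put
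\[
V(t)=\sum_{\substack{n\le N\\ m(n)\in\A}}a_n|e^{i\lambda_nt}-1|.
\]
Using $d_k(q^km)\le d_k(q^k)d_k(m)$ and \eqref{eq:mass}, we obtain
\[
\int V\,d\mu\ll\frac1{L^2}\sum_{q\le N^{1/k}}d_k(q^k)\,q^{1/2+k(\theta-1)}\sum_{m\le N/q^k}a_m
\ll\frac BL\sum_{q\ge1}\frac{d_k(q^k)}{q^{k-1/2}}\ll\frac BL.
\]
The function $V$ is even and nonnegative. So by \eqref{eq:large} there is $t_0\in[X^{1/4},X]$ with $V(t_0)\ll B/L$.

\subsection*{Step 3: shifting to the left}
Let $u$ be as in Lemma \ref{lem:dip}. For every $n$,
\[
\big|\cos(\lambda_n(t_0-u)+\varphi)-\cos(-\lambda_nu+\varphi)\big|\le|e^{i\lambda_nt_0}-1|\le2.
\]
Hence \eqref{eq:rest} gives
\[
|F_M(t_0-u)-F_M(-u)|\le V(t_0)+O(B\ell^{-2})\ll B\ell^{-2}.
\]
By Lemma \ref{lem:dip}, $F_M(t_0-u)\le-\frac12c_4B\ell^{-7/6}$. Since $0<u=o(1)$, the point $t_0-u$ lies in $[\frac12X^{1/4},X]$. This proves Proposition \ref{prop} in the second case, and completes the proof of Theorem \ref{thm:main}. \qed

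\end{document}
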